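\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\arabic*.}

\title[Positive curvature and almost maximal symmetry rank]{Diffeomorphism Classification of Positively Curved Manifolds with Almost Maximal Symmetry Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\hp}{\mathbb{HP}}
\newcommand{\II}{\mathcal I}
\newcommand{\U}{\mathsf U}
\newcommand{\GO}{\mathrm{G/O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}[1]{\textbf{\textit{#1}}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
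\newtheorem{exa}[theorem]{Example}

\begin{document}

\begin{abstract}
We show that a closed simply connected manifold of dimension at least $8$ with positive sectional curvature and almost maximal symmetry rank is diffeomorphic to a sphere, a complex projective space or the quaternionic projective plane. This was previously known up to homeomorphism.
\end{abstract}
\maketitle

\section{Introduction}

Few closed manifolds are known to carry positive sectional curvature, and most classification results for them belong to the \textit{Grove Symmetry Program}; see \cite{Se} for a survey. A basic measure of symmetry is the \df{symmetry rank}, the rank of the isometry group. Grove and Searle \cite{GS94} showed that in dimension $n$ it is at most $\lfloor\frac{n+1}2\rfloor$, and that a simply connected manifold attaining this bound is diffeomorphic to a sphere or a complex projective space. Below the maximum, control of the smooth structure is lost. For $n\ge10$ and rank at least $\frac n4+1$, Wilking \cite{Wi} obtains a homeomorphism to a sphere or a quaternionic projective space, or a homotopy equivalence to a complex projective space. In the last case only finitely many diffeomorphism types are possible \cite{DW}.

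This paper concerns \df{almost maximal symmetry rank}, that is, rank $\lfloor\frac{n-1}2\rfloor$. Here the diffeomorphism types are known in dimensions $4$ \cite{HK,GW} and $5$ \cite{Ro}. Dimensions $6$ and $7$ are exceptional, as they contain a flag manifold and the Eschenburg spaces. For $n\ge8$, Fang and Rong \cite{FR} gave a classification up to homeomorphism. This left open whether an exotic sphere or an exotic complex projective space can occur. We prove that they cannot.

\begin{maintheorem}\label{main:A}
Let $M$ be a closed simply connected Riemannian manifold of dimension $n\ge8$ with positive sectional curvature and symmetry rank at least $\lfloor\frac{n-1}2\rfloor$. Then $M$ is diffeomorphic to $\Sph^n$, $\cp^{n/2}$ or $\hp^2$.
\end{maintheorem}

The diffeomorphism theorems of \cite{GS94,GS97,GK} assume fixed point cohomogeneity at most one. For a torus this produces a circle with a fixed point component of codimension two, and hence an orbit space with boundary. The content of Theorem \ref{main:A} is the case where there is no such circle. In odd dimensions we then prove more.

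\begin{maintheorem}\label{main:B}
Let $M$ be as in Theorem \ref{main:A} with $n=2l+1$, and let $T$ be an $l$-torus of isometries in which no circle has a fixed point component of codimension two. Then $T$ contains circles $C$ that act without fixed points and freely outside finitely many orbits. For each of them, $M$ is $C$-equivariantly diffeomorphic to a sphere with a linear action. In particular, the orbifold $M/C$ is diffeomorphic to a weighted complex projective space.
\end{maintheorem}

\begin{maincor}\label{main:C}
In the situation of Theorem \ref{main:B}, let $\Gamma\subset T$ be a finite group acting freely. Then $M/\Gamma$ is diffeomorphic to a lens space.
\end{maincor}

\begin{rem}
We do not show that the diffeomorphisms can be chosen equivariant under the whole torus.
\end{rem}

The geometric idea comes from the classification of fixed point homogeneous orbifolds by Nienhaus and Wulle \cite{NW}, which extends \cite{GS97}. There, concavity of the distance to a fixed point component gives a double disk bundle. The bundle is recovered from two pieces of data: the slice at the soul orbit, and the generic isotropy along the fixed point component. Our $M$ is not fixed point homogeneous, but its isotropy strata are. We run the argument on all strata through one orbit at once, with a single vector field. This linearizes them compatibly and leads to an equivariant homotopy equivalence with a linear model. It is a diffeomorphism over the low-dimensional strata and over those strata of codimension two that contain the chosen orbit.

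It remains to deform this map into a diffeomorphism. In odd dimensions we first divide by a circle, so that the model becomes one of the weighted projective spaces of \cite{NW}, with isolated singularities. The dimension is now even, and the only obstruction is the normal invariant. We show that this invariant is supported near a single orbit, and conclude that it is divisible by a power of the Hopf element $\eta$. For $n\ge16$ the relation $\eta^4=0$ finishes the proof. Lower dimensions use the first homotopy groups of $\GO$, and dimensions $10$ and $11$ also use scalar curvature.

The link between circle actions and multiplication by $\eta$ is due to Bredon \cite{Br}, and normal invariants of actions on homotopy spheres were studied extensively by Schultz, see \cite{Sch}. The stable splitting in Lemma \ref{lem:facet} is a variant of the one in \cite{BBCG}.

\subsection*{Structure}
Section \ref{sec:prelim} collects the results we quote. Section \ref{sec:examples} describes the linear models. The geometric work is in Section \ref{sec:geometry}, which ends with the construction of the comparison map. In Section \ref{sec:normal} we compute its normal invariant and prove the main results.

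\tableofcontents

\section{Preliminaries}\label{sec:prelim}

\subsection{Positive curvature and torus actions}

\begin{theorem}\label{thm:known}
Let $M^n$ be closed, connected and positively curved.
\begin{enumerate}
\item \cite{Su,GS94} Every isometric torus action on $M$ has an orbit of dimension at most one.
\item \cite{GS94,GS97} Let $n\ge4$, and let a circle of isometries have a fixed point component $F$ of codimension two. Along every nontrivial geodesic of $M/\U(1)$ that avoids $F$, the distance to $F$ is concave and not constant. If $\pi_1(M)=0$, then $M$ is diffeomorphic to $\Sph^n$ or $\cp^{n/2}$.
\item \cite{FR} Under the assumptions of Theorem \ref{main:A}, $M$ is homeomorphic to $\Sph^n$, $\cp^{n/2}$ or $\hp^2$.
\end{enumerate}
\end{theorem}

By Kramer and Stolz \cite{KS}, a smooth manifold homeomorphic to $\hp^2$ is diffeomorphic to it.

Let a torus $T$ act smoothly on a closed manifold $\Sigma$ with the integral homology of a sphere. Then $\Sigma^T$ is empty or an integral homology sphere, and the \df{Borel formula} \cite{Bo} states
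$$\dim\Sigma-\dim\Sigma^T=\sum_H\big(\dim\Sigma^H-\dim\Sigma^T\big).$$
Here $H$ runs over the subtori of corank one and $\dim\emptyset=-1$.

We take two facts from \cite{HY}. A torus action on a closed simply connected manifold lifts to every principal circle bundle. On a closed $2$-connected manifold, every equivariant complex line bundle is the product with a character.

\subsection{Normal invariants}\label{sub:normal}
We refer to \cite{Wa,MM} for surgery theory. A map $f$ is a \df{diffeomorphism over} a closed set $A$ if $f^{-1}(U)\to U$ is a diffeomorphism for some neighborhood $U$ of $A$.

Let $N$ be a compact simply connected manifold of dimension $2l\ge6$. A homotopy equivalence $f\colon (N',\partial N')\to (N,\partial N)$ that is a diffeomorphism over $\partial N$ has a \df{normal invariant} $\nu(f)\in[N/\partial N,\GO]$. Since $L_{2l+1}(\Z)=0$, the surgery exact sequence gives

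\begin{theorem}\label{thm:surgery}
The class $\nu(f)$ determines $f$ up to diffeomorphism of $N'$ and homotopy relative to the boundary. If $\nu(f)=0$, then $f$ is homotopic to a diffeomorphism relative to a collar of the boundary.
\end{theorem}

The space $\GO$ is an infinite loop space \cite{BV}, so the generator $\eta$ of $\pi_1^s=\Z_2$ acts on its homotopy groups. We will use
\begin{equation}\label{eq:groups}
\eta^4=0,\qquad \pi_7(\GO)=\pi_{11}(\GO)=0,\qquad \pi_{10}(\GO)\cong\Theta_{10}\cong\Z_6,
\end{equation}
where $\Theta_{10}$ is the group of homotopy $10$-spheres \cite{KM}. The element of order two in $\Theta_{10}$ has nonzero $\alpha$-invariant, whereas $\alpha$ vanishes on closed spin manifolds of positive scalar curvature \cite{Hi}.

Let $E$ be the connective spectrum of $\GO$ with its homotopy groups above degree $2l$ killed. Then $[N/\partial N,\GO]=E^0(N,\partial N)$. For a torus $H$, we write $E^*_H$ for the $E$-cohomology of the Borel construction.

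\begin{lem}\label{lem:borel}
Suppose that $f$ is equivariant under a torus $H$, and is a diffeomorphism over an invariant subcomplex $A\supset\partial N$. Then $\nu(f)$ is the restriction of a class in $E^0_H(N,A)$.
\end{lem}
\begin{proof}
Let $Q$ be a closed, highly connected manifold with a free $H$-action. The map $N'\times_HQ\to N\times_HQ$ is a homotopy equivalence and a diffeomorphism over $A\times_HQ$. It therefore has a normal invariant relative to $A\times_HQ$. The map is transverse to a fiber $N$, so this class restricts to $\nu(f)$. As $E$ is truncated, the class extends to the full Borel construction when $Q$ is sufficiently connected.
\end{proof}

Let $\tau$ be the tangent bundle of $N$. Atiyah duality \cite{At} identifies $E^0(N,\partial N)$ with the homology $E_0(N^{-\tau})$ of the Thom spectrum. Likewise it identifies the compactly supported cohomology $E^0_c(U)$ of an open subset of the interior with $E_0(U^{-\tau})$, compatibly with inclusions. The collapse $\kappa\colon N/\partial N\to\Sph^{2l}$ is dual to the inclusion of the bottom cell of $N^{-\tau}$.

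\section{Examples}\label{sec:examples}

In this section we describe the linear actions with which $M$ will be compared. Throughout, $l\ge4$, $\eps\in\{0,1\}$ and $\II=\{0,\dots,l-1+\eps\}$.

\subsection{Spheres}

\begin{exa}\label{exa:model}
Let $\Sph=\Sph^{2l+\eps}$ be the unit sphere of $V=\C^\II\oplus\R^{1-\eps}$. For positive integers $a_i$, $i\in\II$, with greatest common divisor one, the torus
$$T=\Big\{t\in\U(1)^\II\ \Big|\ \prod t_i^{a_i}=1\Big\}$$
acts on $\Sph$ with cohomogeneity $l+1$. Its weights are the characters $w_i(t)=t_i$.
\end{exa}

For $I\subset\II$ put
$$\Sph_I=\{z\in\Sph\mid z_i=0\text{ for all }i\in I\},\qquad T_I=T\cap\U(1)^I.$$
We write $i$ for $\{i\}$. If $I$ is the set of vanishing complex coordinates of $z$, then the isotropy group of $z$ is $T_I$. This group is connected if $a_i=1$ for some $i\in I$, and $T_i\cong\Z_{a_i}$. We call $I$ \df{admissible} if $T_I\ne1$, that is, if $|I|\ge2$, or $I=\{i\}$ with $a_i>1$. In that case $w_i$ is nontrivial on $T_I$ exactly for $i\in I$. For every $I\neq\emptyset$, the torus $T$ acts on $\Sph_I$ through all of $\U(1)^{\II\setminus I}$.

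The orbit space $P=\Sph/\U(1)^\II$ has dimension $l$. It is a simplex if $\eps=1$ and the suspension of a simplex if $\eps=0$. The image $P_I$ of $\Sph_I$ is a face of dimension $l-|I|$, and a face of dimension $d\ge2$ has $d+\eps$ facets. We set
$$\Sph^{(j)}=\bigcup_{|I|\ge l-j}\Sph_I,$$
the preimage of the $j$-skeleton. The orbits in $\Sph^{(0)}$ are the \df{vertices}. They are $l+1$ circles if $\eps=1$, and the two poles if $\eps=0$. Note that $\Sph\setminus\Sph^{(0)}$ is $(2l-2)$-connected.

\subsection{Weighted projective spaces}
Let $\eps=1$. A circle $C\subset T$ with nonzero weights $c_0,\dots,c_l$ has as quotient the positively curved orbifold $\cp[c_0,\dots,c_l]$. We call $C$ \df{pseudofree} if the $c_i$ are also pairwise coprime. Equivalently, $C$ has no fixed points and acts freely off the vertices.

\begin{lem}\label{lem:pseudofree}
Let $\eps=1$. Every finite subgroup $\Gamma\subset T$ acting freely on $\Sph$ lies in a pseudofree circle of $T$. In particular, pseudofree circles exist.
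\end{lem}
\begin{proof}
Let $L=\{c\in\Z^{l+1}\mid\sum a_ic_i=0\}$. The group $\Gamma$ is cyclic, say of order $q$. It is generated by $\exp(2\pi iu/q)$ for some $u\in L$ whose coordinates are prime to $q$. Call $c$ bad at a prime $p$ if $p$ divides two of its coordinates. We need a point of $u+qL$ that has no zero coordinate and is bad at no prime.

No point of $u+qL$ is bad at a divisor of $q$. For any other prime $p$, the proportion $\beta_p$ of bad classes in $L/pL$ is less than one: choose $i$ with $p\nmid a_i$, set the other coordinates equal to $1$, and solve for $c_i$ modulo $p$. Moreover $\beta_p=O(p^{-2})$. Hence the points of $u+qL$ that are not bad at any $p\le p_0$ have density at least some $\delta>0$ independent of $p_0$.

In a ball of radius $\rho$, the number of points of $L$ without zero coordinate that are bad at $p$ is $O(\rho^l/p^2)$, uniformly in $p$. So the primes $p>p_0$ exclude a set of upper density $O(1/p_0)$, which is less than $\delta$ for large $p_0$.
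\end{proof}

\section{Manifolds with almost maximal symmetry rank}\label{sec:geometry}

Let $M$ be as in Theorem \ref{main:A} and fix a torus of isometries of rank $\lfloor\frac{n-1}2\rfloor$. By Section \ref{sec:prelim} we may assume that no circle in this torus has a fixed point component of codimension two, and that $M$ is homeomorphic to a sphere or a complex projective space.

We define a homotopy sphere $\Sigma^{2l+\eps}$, with an effective action of a torus $T$ of rank $l-1+\eps$, by Table \ref{tab:cases}. In the last row $T$ is the lifted torus, including the principal circle, and $\Sigma$ carries an invariant connection metric. In every case no circle in $T$ fixes a submanifold of codimension two in $\Sigma$. The subgroup $C\subset T$ will not be needed before Section \ref{sec:normal}.

\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\centering
\begin{tabular}{|c|c|c|c|}
\hline
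Type of $M$&$\eps$&$\Sigma$&$C$\\\hline\hline
$\Sph^{2l}$&$0$&$M$&trivial\\\hline
$\Sph^{2l+1}$&$1$&$M$&a pseudofree circle\\\hline
$\cp^l$&$1$&circle bundle of a generator of $H^2(M)$&the principal circle\\\hline
\end{tabular}
\medskip
\caption{The three cases.}\label{tab:cases}
\end{table}

We begin with the isotropy structure. Statements of this kind are known, compare \cite{FR,Ay}. We include a proof because the finite isotropy groups matter to us.

\begin{theorem}[Structure Theorem]\label{thm:structure}
One can identify $T$ with a torus as in Example \ref{exa:model} such that the following hold.
\begin{enumerate}
\item If $T_q\ne1$ for $q\in\Sigma$, then $T_q=T_{I(q)}$ for a unique admissible set $I(q)$, and the nontrivial part of the slice representation is $\C^{I(q)}$.
\item For admissible $I\ne\II$, the fixed point set $\Sigma_I$ of $T_I$ is connected and has codimension $2|I|$. It consists of the points with $I\subset I(q)$.
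\item The set $\Sigma_\II=\Sigma^T$ is empty if $\eps=1$ and consists of two points if $\eps=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
A subtorus of rank $r\ge1$ has fixed point set of codimension at least $2r+2$. Otherwise its normal weights would be linearly independent, and some circle would fix a submanifold of codimension two. This proves 3.

Let $\eps=1$. A nonempty fixed point set of a subtorus of corank one is then a single circle orbit. By the Borel formula there are $l+1$ of these vertices $\gamma_0,\dots,\gamma_l$. Write the isotropy group of $\gamma_i$ as $\ker w_i$. For a subtorus $H$, the Borel formula on $\Sigma^H$ gives
$$\dim\Sigma^H+1=2\,\#\{i\mid H\subset\ker w_i\}.$$
Hence any $l$ of the $w_i$ are linearly independent. For $i\ne k$, the identity component of $\ker w_i\cap\ker w_k$ fixes a homology $3$-sphere of cohomogeneity one, which we call an edge. It is the standard $\Sph^3$, and $T$ acts on it with weights $\pm w_i$, $\pm w_k$. So the slice representation at $\gamma_i$ is the sum of the $w_k$ with $k\ne i$.

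Let $\eps=0$. We call the two fixed points vertices, and let $w_0,\dots,w_{l-1}$ be the weights at one of them. Any $l-1$ of these are independent. The identity component of $\ker w_i$ fixes a $2$-sphere through both vertices, again called an edge. So the other vertex has the same weights.

In both cases the action is effective, so the $w_i$ embed $T$ in $\U(1)^\II$. All coefficients of the relation between them are nonzero. After changing signs of weights, $T$ is as in Example \ref{exa:model}, and the slices at the vertices agree with those of $\Sph$.

Now let $H=T_q\neq1$ and let $F$ be the component of $\Sigma^H$ through $q$. Its image in $M$ is totally geodesic, and so contains an orbit of dimension at most one. All such orbits lie in the images of the edges. Since the isotropy is constant on an edge away from its vertices, $F$ contains a vertex. Let $I=\{i\mid w_i|_H\ne1\}$. Then $H\subset T_I$, and both groups have the same fixed vectors at this vertex. Hence $T_I$ fixes $F$, so $H=T_I$ and 1.\ follows. Finally, any two vertices fixed by $T_I$, $I\neq\II$, are joined by an edge fixed by $T_I$. This gives 2.
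\end{proof}

We call the sets $\Sigma_I$ \df{strata}, and for $j\le l-2$ we define $\Sigma^{(j)}$ as in the model. A function on a union of strata is called \df{smooth} if it is smooth on each stratum. In slice coordinates such a union is a union of coordinate subspaces, so a smooth function extends locally, by inclusion and exclusion over the coordinate projections. With a partition of unity and averaging, smooth equivariant functions extend to smooth equivariant functions on $\Sigma$.

For $t\in\II$ let $K_t$ be the union of the strata $\Sigma_I$ with $t\notin I$. The next lemma is a simultaneous version of the uniqueness lemmas of \cite{GS97,NW}.

\begin{lem}[Uniqueness Lemma]\label{lem:unique}
There is an equivariant map $K_t\to\Sph$ that restricts to a diffeomorphism $\Sigma_I\to\Sph_I$ on every stratum contained in $K_t$.
\end{lem}
\begin{proof}
Let $t=0$ and $K=K_0$. Put
$$e=\Sigma_{\II\setminus0},\qquad Z=\{q\in K\mid0\in I(q)\}.$$
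Thus $e$ is a circle orbit if $\eps=1$, and a $2$-sphere meeting $Z$ in its poles if $\eps=0$.

Let $\Sigma_I$ be a maximal stratum of $K$. Then $Z\cap\Sigma_I=\Sigma_{I\cup0}$ has codimension two in $\Sigma_I$, and $T_{I\cup0}$ acts transitively on its normal circles. Let $d_I$ be the distance to it, measured in $\Sigma_I$. By Theorem \ref{thm:known}, applied to the image of $\Sigma_I$ in $M$, the function $d_I$ is concave and nonconstant along geodesics of $\Sigma_I/T$ that avoid $Z$. Close to $Z$, the different functions $d_I$ and their gradients agree on intersections, since the strata are totally geodesic and meet orthogonally. There we write $d$ for all of them. Further away they need not agree.

Call a vector at $q\in K\setminus Z$ \df{ascending} if it is fixed by $T_q$ and every $d_I$ defined at $q$ has positive derivative in its direction. By the first variation formula, ascending vectors form a convex cone. An ascending vector extends to a local invariant vector field, which is tangent to all strata and is ascending at nearby points of $K$.

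\smallskip
\noindent\textbf{Claim:} Let $q\in K\setminus(Z\cup e)$ and let $c\colon[0,1]\to\Sigma_{I(q)}$ be a shortest geodesic from $q$ to $e$ within this stratum. Then $c'(0)$ is ascending.

\smallskip
The geodesic is horizontal, and by minimality its isotropy is constant on $[0,1)$. So it projects to a geodesic of $\Sigma_I/T$ whenever $q\in\Sigma_I$. Its endpoint $y$ is not a pole, because geodesics in $K$ normal to $e$ at a pole lie in $Z$. Hence $d_I\circ c$ is concave and nonconstant. Some element of $T_y$ acts as $-1$ on the normal space of $e$ in $\Sigma_{I(q)}$. So $d_I$ has the same derivative in the directions $\pm c'(1)$, and by the first variation formula this derivative is at most zero. Thus $d_I\circ c$ is nondecreasing, and the claim follows.

\smallskip
Let $H=T_{\II\setminus0}$. If $\eps=0$, Fermi coordinates $(s,\zeta)$ identify a neighborhood of $e\setminus Z$ with an open subset of
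$$T\times_H\big((-1,1)\times\C^{\II\setminus0}\big).$$
If $\eps=1$ the same holds without the coordinate $s$, and all terms involving $s$ are to be dropped. Let $\gamma$ be the orbit $\{s=0,\zeta=0\}$. By the claim, the radial field $-\zeta\partial_\zeta$ is ascending for small $\zeta\ne0$. If $s_0$ is close to $1$, then $-s\partial_s$ is ascending for $|s|=s_0$ and small $\zeta$. Near the box $B=\{|s|\le s_0,\ |\zeta|\le\rho\}$, with $\rho$ small, set
$$Y=-\psi(|\zeta|)\,s\partial_s-\zeta\partial_\zeta,$$
where $\psi\ge0$ equals $1$ near $0$ and vanishes near $\rho$. Then $B$ is forward invariant, all trajectories in $B$ converge to $\gamma$, and $Y$ is ascending along $K\cap\partial B$.

By the claim and a partition of unity, $Y$ extends to an invariant field on $K\setminus Z$ that is smooth on each stratum, ascending outside $B$, and equal to $\nabla d$ near $Z$. By compactness, every trajectory outside $\gamma$ comes from $Z$ and converges to $\gamma$.

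Carry out the same construction in $\Sph$. The coordinates $(s,\zeta)$ identify neighborhoods of the two orbits $\gamma$, together with their strata and vector fields. Rescale both fields away from $\gamma$ and $Z$, so that all trajectories take the same time from a level $\{d=\delta\}$ to the boundary of a small tube around $\gamma$. The flows then extend the identification equivariantly to $K\setminus Z$, by diffeomorphisms on the strata.

On a stratum $\Sigma_I$ with $0\notin I$, the set $\{d\le\delta\}$ is a disk bundle over $\Sigma_{I\cup0}$ whose boundary circles are the orbits of $T_{I\cup0}$. The same holds in $\Sph$, with the same group. Our map is equivariant and radial on this bundle, hence linear on the fibers. It therefore extends over $\Sigma_{I\cup0}$ as a diffeomorphism.
\end{proof}

We can now compare $\Sigma$ with $\Sph$. From here on, number the indices so that $a_0$ is the smallest of the $a_i$, and put
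\begin{equation}\label{eq:j}
j=\min\{3,\lfloor l/2\rfloor-1\},\qquad A=\Sph^{(j)}\cup\bigcup_{t\ne0,\ a_t>1}\Sph_t.
\end{equation}
Note that $1\le j\le l-3$ and $2(l-j)>l+1$.

\begin{theorem}\label{thm:map}
There is a smooth $T$-equivariant homotopy equivalence $F\colon\Sigma\to\Sph$ that is a diffeomorphism over $A$.
\end{theorem}
\begin{proof}
Let $\Lambda$ be the union of all strata, and let $A'\subset K_0$ be the union of strata corresponding to $A$. Let $h\colon K_0\to\Sph$ be given by Lemma \ref{lem:unique}, with complex coordinates $h_t$. We first extend $h$ to a smooth equivariant map $z\colon\Sigma\to V$ with the following properties.
\begin{enumerate}[label=\alph*)]
\item On each stratum $\Sigma_I$ with $t\notin I$, the coordinate $z_t$ vanishes exactly on $\Sigma_{I\cup t}$, and does so transversally.
\item If $t\ne0$ and $a_t>1$, then $z_t$ vanishes exactly on $\Sigma_t$, and does so transversally.
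\end{enumerate}

For $z_0$, extend $h_0$ by zero to $\Lambda$ and then smoothly to $\Sigma$. The real coordinate, if present, is extended as an invariant function.

For $t\ne0$ we choose a smooth function $\sigma_t$ of weight $w_t$ on $\Sigma$ satisfying a) and b). If $a_t=1$, take the $t$-th coordinate of the map $K_t\to\Sph$ of Lemma \ref{lem:unique} and extend it in the same way as $h_0$. If $a_t>1$, then $\Sigma_t$ is an invariant sphere of codimension two, so it is the transverse zero set of an invariant section of an equivariant line bundle. This bundle is the product with a character. Restriction to an edge that meets $\Sigma_t$ transversally shows that the character is $\pm w_t$. Take for $\sigma_t$ this section or its conjugate.

On a stratum $\Sigma_I$ with $0,t\notin I$, the torus acts through all of $\U(1)^{\II\setminus I}$ in the coordinates $h$. So $\sigma_t$ is the product of $h_t$ with a smooth invariant function, which has no zeros by a). The union of these strata has a contractible orbit space, namely a union of faces of $P$ that share a face of positive dimension. Hence $h_t=\sigma_t\exp\varphi_t$ on this union, for a smooth invariant function $\varphi_t$. Extend $\varphi_t$ to $\Sigma$ and put $z_t=\sigma_t\exp\varphi_t$. On strata with $t\in I$, both $z_t$ and $h_t$ vanish by equivariance. Thus $z$ extends $h$.

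For $q\in\Lambda$ we now have $z_t(q)=0$ if and only if $t\in I(q)$. In particular $F=z/|z|$ is defined near $\Lambda$. We check that it is a local diffeomorphism along $A'$. Along $\Sigma_t$, with $t\neq0$ and $a_t>1$, this follows from b) and the fact that $h|_{\Sigma_t}$ is a diffeomorphism. At $q\in\Sigma^{(j)}$ the set $I=I(q)$ has at least three elements. Here $F$ is a diffeomorphism on $\Sigma_I\subset K_0$. The normal space of $\Sigma_I$ is the sum of its normal planes in the strata $\Sigma_{I\setminus i}$, $i\in I$. By a), $dF$ maps the $i$-th plane isomorphically onto the $i$-th coordinate plane.

Let $\mathcal X\subset V$ be the cone over $\Sph^{(j)}$. By the last paragraph, $z^{-1}(\mathcal X)$ meets a small closed invariant neighborhood of $\Lambda$ only in $\Sigma^{(j)}$. Off $\Lambda$ the action is free, and $z$ is a section of a vector bundle over a manifold of dimension $l+1$. In this bundle $\mathcal X$ defines finitely many subbundles of codimension $2(l-j)>l+1$. After a small perturbation away from $\Lambda$, which preserves b), we therefore have $z^{-1}(\mathcal X)=\Sigma^{(j)}$.

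Now $z$ has no zeros, so $F$ is defined everywhere, and $F^{-1}(A)=A'$. As $F$ maps $A'$ bijectively onto $A$ and is a local diffeomorphism along it, $F$ is a diffeomorphism over $A$. In particular it has degree $\pm1$.
\end{proof}

\section{The normal invariant}\label{sec:normal}

Let $C\subset T$ be as in Table \ref{tab:cases}. By Theorem \ref{thm:structure}, $\Sigma$ and $\Sph$ have the same isotropy groups. So $\Sigma/C$ and $\Sph/C$ are positively curved orbifolds of dimension $2l$ that are singular at most at the vertices. In the first and last row of the table, $\Sigma/C=M$, and $\Sph/C$ is the standard $\Sph^{2l}$ or $\cp^l$.

Remove small invariant tubes around the vertices of $\Sph$, and their preimages under $F$. By excision, $F$ restricts to a homology equivalence of the simply connected complements. Dividing by $C$ gives a homotopy equivalence
$$f\colon N'\to N$$
of compact simply connected $2l$-manifolds. It is equivariant under $\bar T=T/C$ and is a diffeomorphism over $\partial N$. We identify the interior of $N$ with $(\Sph\setminus\Sph^{(0)})/C$. Since $C$ acts freely off the vertices, $E^0_T(\Sph,\Sph^{(0)})=E^0_{\bar T}(N,\partial N)$. By Lemma \ref{lem:borel} and Theorem \ref{thm:map}, $\nu(f)$ comes from $E^0_T(\Sph,A)$.

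\begin{theorem}\label{thm:eta}
We have $\nu(f)=\kappa^*(\eta^{j+1}y)$ for some $y\in\pi_{2l-j-1}(\GO)$.
\end{theorem}

Before proving this, we deduce the results of the introduction.

\begin{proof}[Proof of Theorems \ref{main:A} and \ref{main:B} and Corollary \ref{main:C}]
We show that $\nu(f)=0$, using \eqref{eq:groups} and \eqref{eq:j}.

\smallskip
\noindent Case $l\ge8$: Here $j=3$, and $\eta^4=0$.

\smallskip
\noindent Case $l\in\{4,6,7\}$: For $l=4$ we have $j=1$ and $\eta y\in\pi_7(\GO)=0$. For $l=6$ and $l=7$ we have $j=2$, and $\eta^2y$, respectively $y$, lies in $\pi_{11}(\GO)=0$.

\smallskip
\noindent Case $l=5$: If $N$ is not spin, then $w_2$ is nonzero on some $2$-sphere in $N$. The corresponding cell of $N^{-\tau}$ is attached to the bottom cell by $\eta$. So $\kappa^*$ kills all multiples of $\eta$.

Suppose that $N$ is spin and $\nu(f)\ne0$. Then $\eta^2y$ is the element of order two in $\pi_{10}(\GO)$. By Theorem \ref{thm:surgery}, $N'$ is diffeomorphic to $N\#S$ relative to the boundary, where $S$ is a homotopy sphere with $\alpha(S)\ne0$. The double of $N$ is a spin boundary, so the closed manifold $N'\cup_\partial(-N)$ has a spin structure with $\alpha\ne0$. On the other hand, near each vertex the map $\Sigma/C\to\Sph/C$ is isotopic, in orbifold normal coordinates, to a linear isometry. So $N'\cup_\partial(-N)$ is the connected sum of $\Sigma/C$ and $\Sph/C$ at all vertices. The construction of Gromov and Lawson \cite{GL} is equivariant under the local groups, and gives it a metric of positive scalar curvature. This is a contradiction.

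\smallskip
By Theorem \ref{thm:surgery}, $f$ is homotopic to a diffeomorphism relative to a collar. The homotopy lifts to the principal $C$-bundles, starting at $F$. Extending its end by $F$ on the tubes gives a $C$-equivariant diffeomorphism $\Sigma\to\Sph$. This proves Theorem \ref{main:A} in all three cases of Table \ref{tab:cases}. The circles in Theorem \ref{main:B} are exactly the pseudofree ones, so Theorem \ref{main:B} and Corollary \ref{main:C} follow with Lemma \ref{lem:pseudofree}.
\end{proof}

For the proof of Theorem \ref{thm:eta}, write $D_R=\bigcup_{r\in R}\Sph_r$ for $R\subset\II$. The geometry has trivialized the normal invariant on the spheres $\Sph_s$ with $s\ne0$ and $a_s>1$. If $a_s=1$, no stratum of $\Sigma$ corresponds to $\Sph_s$, and we use the following lemma instead.

\begin{lem}\label{lem:facet}
Let $|R|\le j+\eps$, and let $s\notin R$ satisfy $a_s=1$. For every class $x\in E^0_T(\Sph,D_R\cup\Sph^{(j)})$ there is a class in $E^0_T(\Sph,D_{R\cup s}\cup\Sph^{(j)})$ with the same image in $E^0_T(\Sph,\Sph^{(0)})$.
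\end{lem}
\begin{proof}
Put $B_k=D_R\cup\Sph^{(k)}$. We first show that
\begin{equation}\label{eq:zero}
E^0_T(\Sph_s,\Sph_s\cap B_j)\longrightarrow E^0_T(\Sph_s,\Sph_s\cap B_{j-1})\quad\text{is zero.}
\end{equation}

Let $J=\II\setminus s$. Since $a_s=1$, the projection $T\to\U(1)^J$ is an isomorphism, and we identify these groups. Embed $P_s$ in $\Sph_s$ as the set where all $z_i\ge0$. For $I\subset J$ the face $P_{I\cup s}$ is fixed by $\U(1)^I$. If $Q\subset P_s$ is a union of faces with preimage $\tilde Q\subset\Sph_s$, we thus have maps
$$(Q\cap P_{I\cup s})\times B\U(1)^I\to\tilde Q\times_TET.$$
Stably, $B\U(1)_+$ splits as $S^0\vee\cp^\infty$. So we obtain a stable map
$$\bigvee_{I\subset J}(Q\cap P_{I\cup s})_+\wedge(\cp^\infty)^{\wedge I}\longrightarrow(\tilde Q\times_TET)_+,$$
natural in $Q$. For a face $P_{I'\cup s}$ relative to its boundary, this is a suspension of the splitting $\bigvee_{I\subset I'}(\cp^\infty)^{\wedge I}\simeq B\U(1)^{I'}_+$. By induction over the faces, it is a stable equivalence for all $Q$.

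Let $\Delta$ be a face of $P_s$, and let $\Delta_k$ be its intersection with the image of $B_k$. For \eqref{eq:zero} it now suffices to see that $\Delta/\Delta_{j-1}\to\Delta/\Delta_j$ is stably null. If $\dim\Delta\le j$, or if $\Delta$ lies in the image of $D_R$, the target is a point. Otherwise the image of $D_R$ meets $\Delta$ in $|R|$ facets, out of $\dim\Delta+\eps>|R|$. Their union is empty or contractible. After collapsing it if it is nonempty, $\Delta_{j-1}\subset\Delta_j$ become consecutive nonempty skeleta of a contractible complex, so this inclusion is null-homotopic. The map in question is its suspension. This proves \eqref{eq:zero}.

Let $\bar x\in E^0_T(\Sph,B_{j-1})$ be the image of $x$. The space $(\Sph_s\cup B_j)/B_{j-1}$ is the wedge of $\Sph_s/(\Sph_s\cap B_{j-1})$ and a subspace of $B_j/B_{j-1}$. The class $\bar x$ vanishes on the first summand by \eqref{eq:zero}, and on the second because it comes from $x$. So $\bar x$ lifts to $E^0_T(\Sph,\Sph_s\cup B_j)$. Since $j\ge1$, we have $\Sph^{(0)}\subset B_{j-1}$, and the lemma follows.
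\end{proof}

\begin{lem}\label{lem:spin}
Let $T'\subset\bar T$ be a subtorus of rank $r$, and let $U\cong T'\times W$ be an open subset of the interior of $N$ on which $T'$ acts by translation in the first factor. Assume that $W$ has the homotopy type of a point or a circle. Then every compactly supported class in the $T'$-equivariant $E$-cohomology of $U$ of degree zero maps to an element $\kappa^*(\eta^ry)$ of $E^0(N,\partial N)$, where $y\in\pi_{2l-r}(\GO)$.
\end{lem}
\begin{proof}
The underlying class in $E^0_c(U)$ is pulled back from $E^0_c(W)$. Write $T'$ as a product of $r$ circles. The dual class in $E_0(U^{-\tau})$ is then the product of the fundamental classes of these circles with a class on $W$.

Let $\Sph^\circ=\Sph\setminus\Sph^{(0)}$. Lift $T'$ to a subtorus of $T$, and lift $W$ by a section $\sigma\colon W\to\Sph^\circ$, which exists because $H^2(W)=0$. Then $(t,w)\mapsto t\sigma(w)$ lifts the inclusion of $U$ to $\Sph^\circ$. This lift is null-homotopic, as $\Sph^\circ$ is $(2l-2)$-connected and $r+1\le l$. Over $\Sph^\circ$, the bundle $\tau\oplus\R^{1+\eps}$ is equivariantly isomorphic to the product bundle with fiber $V$. So $U^{-\tau}\to N^{-\tau}$ factors through the bottom cell, by means of the stable framing of $U$ that $V$ defines.

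By equivariance, this framing differs from a product framing of $T'\times W$ by the representation $T'\to\mathrm{SO}(V)$. The latter is a pointwise product of $r$ loops, and so is stably homotopic to their block sum. Hence the framing is itself a product of stable framings of the $r$ circles and of $W$. Each framed circle represents $0$ or $\eta$, and the class on $W$ gives an element of $\pi_{2l-r}(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eta}]
If $a_0=1$, choose $R\subset\II\setminus0$ with $j+1+\eps$ elements. The spheres $\Sph_r$ with $r\in R$ and $a_r>1$ lie in $A$, and Lemma \ref{lem:facet} adds the remaining ones, one at a time. If $a_0>1$, then all $a_i>1$. We take $R=\II\setminus0$, so that $D_R\subset A$. In both cases $D_R$ contains the vertices, and $\nu(f)$ comes from $E^0_T(\Sph,D_R)$. In other words, it comes from a compactly supported $\bar T$-equivariant class on $U=(\Sph\setminus D_R)/C$.

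Let $S=\{z\in\Sph\mid z_r>0\text{ for all }r\in R\}$, an open disk, and let $H\cong T_{\II\setminus R}$ be the image of $T_{\II\setminus R}$ in $\bar T$. As $T$ maps onto $\U(1)^R$, we have $U=\bar T\times_HS$.

If $a_0=1$, then $H$ is connected. So $\bar T=T'\times H$ with $T'$ of rank $|R|-\eps=j+1$, and $U=T'\times S$.

If $a_0>1$, then $H$ is finite cyclic and lies in a circle $H'\subset\bar T$. So $\bar T=T'\times H'$ with $T'$ of rank $l-2\ge j+1$, and $U=T'\times(H'\times_HS)$.

In both cases Lemma \ref{lem:spin} applies and gives the result.
\end{proof}

\end{document}
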